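# Every pattern of separation above the second projective level is consistent

Claude

*Autonomous unpublished manuscript*

**Abstract.** For arbitrary sets $X,Y\subseteq\{3,4,\dots\}$ in $L$ we construct a ccc extension of $L$ in which, for all $n\ge3$, separation holds for $\mathbf\Sigma^1_n$ exactly when $n\in X$, and for $\mathbf\Pi^1_n$ exactly when $n\in Y$. In particular, separation can fail on both sides at all these levels at once, and it can hold on both sides at all of them.

## 1. Introduction

For a pointclass $\Gamma$, $\mathrm{Sep}(\Gamma)$ says that any two disjoint sets in $\Gamma$ are separated by a set that lies in $\Gamma$ together with its complement. ZFC decides this at the first two projective levels. At each level $n\ge3$, $V=L$ gives separation on the $\Pi$ side only, while projective determinacy gives it on alternating sides [10]. The best results obtained by forcing over $L$ are the following.

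- Kanovei and Lyubetsky [7] proved that, for any **one** $n\ge3$, separation can fail for both $\mathbf\Sigma^1_n$ and $\mathbf\Pi^1_n$, with lightface counterexamples. Hoffelner [3] combined the failure at $n=3$ with a fragment of Martin's axiom.
- Hoffelner forced $\mathrm{Sep}(\mathbf\Sigma^1_3)$ [2], and recently $\mathrm{Sep}(\Sigma^1_n(a))$ for all $n\ge3$ and all reals $a$ simultaneously [4]. The latter paper also forces $\Pi^1_n$-uniformization at any one level.
- Kanovei and Lyubetsky [9] obtained lightface separation on both sides, at any one level, for sets of **integers**.

Harrington announced in the 1970s that all four combinations can be forced at any one level, and that separation can fail on both sides at all levels $n\ge3$ at once; see the account in [8, §1]. The second claim is also stated without proof at the end of [7]. To my knowledge no proof of it has appeared. Nor do I know of a proof that $\mathrm{Sep}(\mathbf\Sigma^1_n)$ and $\mathrm{Sep}(\mathbf\Pi^1_n)$ can hold together, for even one $n$.

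We prove both claims as special cases of a complete independence theorem.

**Theorem.** Assume $V=L$, and let $X,Y\subseteq\{3,4,\dots\}$. There is a ccc forcing extension in which $2^{\aleph_0}=\aleph_2$ and the following hold for every $n\ge3$.

1. $\mathrm{Sep}(\mathbf\Sigma^1_n)$ holds iff $n\in X$, and $\mathrm{Sep}(\mathbf\Pi^1_n)$ holds iff $n\in Y$.
2. If $n\notin X$, there are two disjoint lightface $\Sigma^1_n$ sets not separable by disjoint $\mathbf\Pi^1_n$ sets. If $n\notin Y$, there are two disjoint lightface $\Pi^1_n$ sets not separable by disjoint $\mathbf\Sigma^1_n$ sets.
3. If $n\in X\setminus Y$, then $\mathrm{Sep}(\Sigma^1_n(a))$ holds for every real $a$.
4. If $n\in Y\setminus X$, then $\Sigma^1_n(a)$-uniformization holds for every real $a$.
5. If $n\in X\cap Y$, then every $\mathbf\Sigma^1_n$ relation with all sections nonempty has a $\mathbf\Sigma^1_n$ uniformization.

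The case $X=Y=\emptyset$ gives the conclusion of [7] at all levels in one model. A further $\sigma$-closed collapse of $\omega_2$ adds no reals, so every pattern is also consistent with CH.

**Sources of the method.** Mutually generic Cohen reals were used to prevent unwanted codes by Jensen and Solovay [6] and by Harrington (see [8]). Iteration along a well-founded order is due to Hechler [1]. The recursion (3) below, the analysis of truth by "possibility" and symmetry, and the definition of separators from possibility appear in Hoffelner [2, 4]. Our non-separation arguments compare three configurations, as in [7].

The new ingredients are a simple ccc coding directly over $L$ (§2), an induction hypothesis that lets each level be treated independently (§3), and auxiliary choice functions that reconcile the two separation properties (§§4–5). We use only standard facts from [5, 10].

**Notation.** Reals are elements of $2^\omega$, the zero real is $0$, and $\langle x,y\rangle$ is a recursive pairing bijection. Put $Z_r=\{x:(r,x)\in Z\}$. Every nonzero real is uniquely of the form
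$$[j,r,x]=0^j{}^\frown1^\frown\langle r,x\rangle\qquad(j\in\omega).$$
We call $r$ its *address*. The *row* $(j,r)$ of a set $C$ is $\{x:[j,r,x]\in C\}$. All constructions take place in $L$.

## 2. An exact $\Sigma^1_3$ coding

Let $\mathcal N$ be the space of functions $2^{<\omega}\to\omega$. For $\xi<\omega_1$, let $f_\xi$ be the $<_L$-least point of $\mathcal N$ that is Cohen generic over the least $L_\gamma\models\mathrm{ZFC}^-$ containing $\langle f_\eta:\eta<\xi\rangle$. The set $F=\{f_\xi:\xi<\omega_1\}$ is $\Sigma_1$ over $L_{\omega_1}$, hence $\Sigma^1_2$ in every ccc extension.

**Lemma 1.** Every uncountable family of pairwise disjoint injective $l$-tuples from $F$ is dense in some nonempty open subset of $\mathcal N^l$.

*Proof.* Otherwise its closure is nowhere dense and coded in some $L_\xi$, $\xi<\omega_1$. Some tuple of the family has all indices above $\xi$. By the product lemma it avoids that closure, which is absurd. ∎

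Let $\mathrm{On}_3(u)$ be the $\Sigma^1_3$ formula
$$\exists g\in\omega^\omega\ \forall f\in F\ \forall^\infty k\ \ f(u{\restriction}k)\le g(k).$$

We define *diagrams* $d$ and their forcings $\mathbb P_d$ by recursion on rank. A diagram consists of a well-founded strict partial order $(I,\prec)$ and, for each $i\in I$, a nice $\mathbb P_{d\restriction I_i}$-name $\dot u_i$ for a real. Here $I_i=\{i':i'\prec i\}$, and we write $I=I(d)$.

A condition is a finite partial function $p$ on $I$ with values $(w^p_i,E^p_i)\in\omega^{<\omega}\times[F]^{<\omega}$. We call $w_i^p$ a *stem*. Put $q\le p$ if $\operatorname{dom}q\supseteq\operatorname{dom}p$ and, for all $i\in\operatorname{dom}p$, we have $w^q_i\supseteq w^p_i$, $E^q_i\supseteq E^p_i$, and
$$q{\restriction}I_i\Vdash f(\dot u_i{\restriction}k)\le w^q_i(k)\qquad\text{for }f\in E^p_i,\ |w^p_i|\le k<|w^q_i|.\tag{1}$$

Conditions with the same stems on their common domain are compatible. So $\mathbb P_d$ is ccc, by the $\Delta$-system lemma.

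Write $d\le d'$ if $d$ is the restriction of $d'$ to a downward closed set. In that case, if $p\in\mathbb P_{d'}$ and $q\le p{\restriction}I(d)$ in $\mathbb P_d$, then $q\cup p{\restriction}(I(d')\setminus I(d))$ extends both $p$ and $q$. Hence $\mathbb P_d$ is a complete suborder of $\mathbb P_{d'}$.

A stem at $i$ of length $k$ can be extended by any sufficiently large value once $\dot u_i{\restriction}k$ is decided. Thus the union $g_i$ of the generic stems at $i$ witnesses $\mathrm{On}_3(u_i)$. For the same reason, $g_i\bmod2$ is not in the extension by $\mathbb P_{d\restriction I_i}$.

**Lemma 2.** $\mathbb P_d$ forces $\{u:\mathrm{On}_3(u)\}=\{\dot u_i:i\in I\}$.

*Proof.* Suppose $p$ forces that $\dot g$ witnesses $\mathrm{On}_3(\dot u)$ and that $\dot u\ne\dot u_i$ for all $i$. For each $f\in F$ choose $m_f$ and $p_f\le p$ forcing $f(\dot u{\restriction}k)\le\dot g(k)$ for all $k\ge m_f$. Put $E(f)=\{f\}\cup\bigcup_iE_i^{p_f}$. Pass to an uncountable $F'\subseteq F$ on which:

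- $m_f=m$ is constant, and the sets $\operatorname{dom}p_f$ form a $\Delta$-system with root $a$;
- the sets $E(f)$ form a $\Delta$-system with root $E$, and $E(f)\setminus E$ is enumerated injectively as $\vec f=(f^0,\dots,f^{l-1})$ with $f^0=f$;
- for $i\in a$, the objects $w_i^{p_f}$, $E_i^{p_f}\cap E$ and $\{\nu:f^\nu\in E_i^{p_f}\}$ do not depend on $f$.

By Lemma 1 the tuples $\vec f$ are dense in a basic open set $O\ne\emptyset$. Increasing $m$, assume that $O$ restricts only values on $2^{<m}$. Fix $e\in F'$ with $\vec e\in O$. Choose $q\le p_e$, $k\ge m$, $v\in2^k$ and $c\in\omega$ such that
$$q\Vdash\ \dot u{\restriction}k=v,\quad\dot g(k)=c,\quad\dot u_i{\restriction}k\ne v\ \ (i\in a).$$

Let $k'>k$ exceed all stem lengths in $q$. Consider the tuples that agree with $\vec e$ on $2^{<k'}$, except that their first entry takes the value $c+1$ at $v$. They form a nonempty open subset of $O$, which therefore contains $\vec f$ for infinitely many $f\in F'$. Choose such an $f$ with $\operatorname{dom}p_f\cap\operatorname{dom}q=a$.

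Let $q'$ agree with $q$ and $p_f$ outside $a$, and put $q'(i)=(w_i^q,E_i^q\cup E_i^{p_f})$ for $i\in a$. Clearly $q'\le q$. For $i\in a$, the condition $q{\restriction}I_i$ forces that $v$ is not an initial segment of $\dot u_i$. So the inequalities (1) for $q\le p_e$ give those for $q'\le p_f$. But then $q'$ forces $c+1=f(\dot u{\restriction}k)\le\dot g(k)=c$. ∎

### Conventions on names

Let $\mathbb B_d$ be the completion of $\mathbb P_d$. For $d\le d'$ we regard it as a complete subalgebra of $\mathbb B_{d'}$. Let $\mathrm{pr}_d(b)$ be the least element of $\mathbb B_d$ above $b$. This map preserves suprema, and $\mathrm{pr}_d(p)=p{\restriction}I(d)$.

A real, set or function *over $d$* is a $\mathbb B_d$-name for one, up to forced equality. We write $R_d$ for the set of all reals of the extension by $\mathbb P_d$, and abbreviate $Z\cap R_d^k$ to $Z\cap R_d$.

**Statements about names are meant to be forced by the empty condition**, in any common extension of the diagrams involved. The choice is immaterial, because the union of those diagrams lies below any common extension and our statements are absolute. Definitions by cases involving names are evaluated in the extension.

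Suppose $Z$ is a relation on reals over a diagram that has a common extension with $d$. Define the relation $\Diamond_dZ$ on $R_d$, over $d$, by
$$\|\dot x\in\Diamond_dZ\|=\mathrm{pr}_d\|\dot x\in Z\|\qquad(\dot x\text{ over }d).$$
Then
$$Z\cap R_d\subseteq\Diamond_dZ,\qquad(\Diamond_{d'}Z)\cap R_d\subseteq\Diamond_dZ\quad\text{for }d\le d'.\tag{2}$$

**Lemma 3.** Suppose $d_1,d_2$ have a common extension, and $d$ is their intersection. Then:

(a) $\mathrm{pr}_{d_2}(b)=\mathrm{pr}_d(b)$ for $b\in\mathbb B_{d_1}$. Hence $(\Diamond_{d_2}Z)\cap R_d=\Diamond_dZ$ for $Z$ over $d_1$.

(b) If $Z_1$ over $d_1$ and $Z_2$ over $d_2$ are disjoint, so are $\Diamond_dZ_1$ and $\Diamond_dZ_2$.

(c) $R_{d_1}\cap R_{d_2}=R_d$.

*Proof.* (a) This holds for conditions, and so for their suprema.

(b) Let $b_i\in\mathbb B_{d_i}$ be disjoint. By (a), $\mathrm{pr}_d(b_1)\wedge b_2=0$, and therefore $\mathrm{pr}_d(b_1)\wedge\mathrm{pr}_d(b_2)=0$.

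(c) Let $p\in\mathbb P_{d_1\cup d_2}$ force $\dot x_1=\dot x_2$, where $\dot x_i$ is over $d_i$. We have $p=p_1\wedge p_2$ with $p_i=p{\restriction}I(d_i)$. Put $b_k=\mathrm{pr}_d(p_1\wedge\|\dot x_1(k)=1\|)$. By (a), $b_k$ is disjoint from $p_2\wedge\|\dot x_2(k)=0\|$. So $p$ forces that $\dot x_1(k)=1$ iff $b_k$ is in the generic filter. ∎

## 3. The induction hypothesis

Define $\Sigma^1_n$ formulas $\mathrm{On}_n$ by
$$\mathrm{On}_{n+1}(u)\iff\exists y\ \neg\mathrm{On}_n([0,\langle u,y\rangle,0])\qquad(n\ge3).\tag{3}$$

Let $\Phi_2$ be the set of parameter-free $\Sigma^1_2$ formulas. Let $\Phi_{n+1}$ consist of the formulas $\exists\vec y\,\psi$, where $\psi$ is a Boolean combination of formulas in $\Phi_n$. Up to equivalence, $\Phi_n$ is the set of $\Sigma^1_n$ formulas.

For each $n\ge2$ we construct a partial order $\mathcal K_n$ of *states*. Here $t\le t'$ means that $t'$ extends $t$. A state $t$ comes with:

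- a diagram $d(t)$ whose index set $I(t)\subseteq\omega_2$ has size at most $\aleph_1$;
- a set $W(t)\subseteq R_t\setminus\{0\}$ over $t$;
- a relation $\varphi^t$ on $R_t$, over $t$, for each $\varphi\in\Phi_n$.

The expressions $R_t$, $\Diamond_t$ and "over $t$" refer to $d(t)$. By CH there are only $\aleph_1$ reals and conditions over $t$. The relation $\varphi^t$ predicts truth in the final model. The set $W(t)$ consists of those $u$ for which $t$ contains a witness to $\mathrm{On}_{n+1}(u)$.

We maintain six properties.

**(K1)** The permutations of $\omega_2$ act on $\mathcal K_n$ by renaming indices, respecting all this structure. A permutation that fixes $I(t)$ pointwise fixes $t$.

**(K2)** If $t\le t'$, then $d(t)\le d(t')$, $W(t)\subseteq W(t')$ and $\varphi^{t'}\cap R_t=\varphi^t$.

**(K3)** If $t\le t_1,t_2$ and $I(t_1)\cap I(t_2)=I(t)$, then $t_1,t_2$ have an upper bound.

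**(K4)** If $\mathcal T\subseteq\mathcal K_n$ has an upper bound, it has a *quiet* one, that is, an upper bound $t^*$ with $W(t^*)=\bigcup_{t\in\mathcal T}W(t)$.

**(K5)** Every increasing sequence of limit length at most $\omega_1$ has a quiet upper bound. For length $\omega_1$, its diagram can be taken to be the union of the diagrams.

**(K6)** For each real $u$ over $t$ there is $t'\ge t$ with $W(t')=W(t)\cup(\{u\}\setminus\{0\})$ and $R_{t'}\ne R_t$.

Given $t\le t_1,t_2$, there is a permutation $\pi$ fixing $I(t)$ pointwise with $I(\pi t_1)\cap I(t_2)=I(t)$. We say that $\pi$ *moves $t_1$ off $t_2$ over $t$*. It fixes all sets of reals over $t$.

Let $\mathcal K_2$ consist of all diagrams with index set as above. Put $W(d)=\{\dot u_i:i\in I(d)\}\setminus\{0\}$, and let $\varphi^d$ be the relation defined by $\varphi$ in the extension by $\mathbb P_d$. Property (K1) is clear, and (K2) is Shoenfield absoluteness. For (K3)–(K5) take unions. For (K6) add one index above all the others, carrying $u$.

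## 4. Pre-states

In §§4–5 fix $n\ge3$ and assume that $\mathcal K_{n-1}$ satisfies (K1)–(K6). The letter $s$ ranges over $\mathcal K_{n-1}$. The level $n$ has one of four *types*:

| Type | N | S | U | B |
|---|---|---|---|---|
| Condition | $n\notin X\cup Y$ | $n\in X\setminus Y$ | $n\in Y\setminus X$ | $n\in X\cap Y$ |

Extend the notation $\psi^s$ to Boolean combinations of formulas in $\Phi_{n-1}$. For $\varphi=\exists\vec y\,\psi\in\Phi_n$ put
$$\varphi[s]=\{\vec x\in R_s:\exists\vec y\in R_s\ \psi^s(\vec x,\vec y)\}.$$
By (K2), this set increases with $s$. Fix the following formulas.

- A negated $\Phi_{n-1}$ formula $\theta(r,x,y)$ such that every $\Pi^1_{n-1}(a)$ binary relation is $\theta(r,\cdot,\cdot)$ for some $r$ recursive in $a$. Put $\kappa(r,x)=\exists y\,\theta$.
- Formulas $\alpha(r,x),\beta(r,x)\in\Phi_n$ such that every pair of $\Sigma^1_n(a)$ sets is $(\alpha_r,\beta_r)$ for some $r$ recursive in $a$.
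- The formula $\chi(r)=\exists x(\alpha\wedge\beta)$, with the leading quantifiers of $\alpha,\beta$ moved to the front. Thus $\chi\in\Phi_n$, and $\chi[s]$ is the projection of $\alpha[s]\cap\beta[s]$.

### Bases

A *base* is a pair $\sigma=(s,h)$. In types N and S, $h=\emptyset$. In types U and B, $h$ is any function $R_s^2\to R_s$ over $s$. We write $\sigma'=(s',h')$, $\sigma_i=(s_i,h_i)$ and $R_\sigma=R_s$. Put $\sigma\le\sigma'$ if $s\le s'$ and $h\subseteq h'$.

In types U and B, a pair $(r,x)\in R_\sigma^2$ is *solved* in $\sigma$ if $\theta^s(r,x,h(r,x))$. In type B let
$$D(\sigma)=\{r\in R_\sigma:(r,x)\text{ is unsolved in }\sigma\text{ for some }x\in R_\sigma\}.$$
In the other types let $D(\sigma)=\emptyset$. This set increases with $\sigma$.

For $\sigma'\ge\sigma$, the *trace* $\mathrm{tr}_\sigma(\sigma')$ is the restriction of $h'$ to those $(r,x)\in R_\sigma\times R_{\sigma'}$ that are solved in $\sigma'$ or have $r\in D(\sigma)$. It is empty in types N and S.

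### Predicates and labels

A *predicate above $\sigma$* is a map $Z$ assigning to each base $\sigma'\ge\sigma$ a relation $Z(\sigma')$ on $R_{\sigma'}$, over $\sigma'$. It must be

- *coherent:* $Z(\sigma'')\cap R_{\sigma'}=Z(\sigma')$ for $\sigma\le\sigma'\le\sigma''$;
- *invariant:* $Z(\pi\sigma')=\pi(Z(\sigma'))$ whenever $\pi$ fixes $I(s)$ pointwise.

It is *monotone* if $Z(\sigma')\subseteq Z(\sigma'')$ whenever $\sigma',\sigma''\ge\sigma$, $s'\le s''$ and $\mathrm{tr}_\sigma(\sigma')\subseteq h''$. In types N and S every predicate is monotone.

The *labels available at $\sigma$* are the monotone unary predicates above bases $\sigma_0\le\sigma$, together with the *absolute labels*. The absolute labels are $\mathsf{Empty}$, $\mathsf{Full}$ and, in type U only, $\mathsf{Sol}$. They are defined on all bases by
$$\mathsf{Empty}(\sigma')=\emptyset,\qquad\mathsf{Full}(\sigma')=R_{\sigma'},$$
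$$\mathsf{Sol}(\sigma')=\{\langle\langle r,x\rangle,h'(r,x)\rangle:(r,x)\text{ solved in }\sigma'\}.$$
The labels form a set in the ground model.

### Pre-states

Let $t=(\sigma,\lambda)$, where $\lambda$ is a function over $\sigma$ from $\omega\times R_\sigma$ to the labels available at $\sigma$. For $\sigma'\ge\sigma$ put
$$C_t(\sigma')=\{[j,r,x]:r\in R_\sigma,\ x\in\lambda(j,r)(\sigma')\},\qquad C(t)=C_t(\sigma).$$
Thus $t$ prescribes the rows of $\mathrm{On}_n$ at its own addresses, for future reals $x$ as well.

We call $t$ a *pre-state* if $W(s)\subseteq C(t)$ and the following *rules* hold at every $r\in R_\sigma$.

- In all types, $\lambda(j,r)\in\{\mathsf{Empty},\mathsf{Full}\}$ for $j\le2$, and at least one of $\lambda(1,r),\lambda(2,r)$ is $\mathsf{Full}$.
- In type N, at least one of $\lambda(3,r),\lambda(4,r)$ is $\mathsf{Empty}$.
- In type S, $\lambda(j,r)=\mathsf{Empty}$ for all but finitely many $j$.
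- In type U, $\lambda(3,r)=\mathsf{Sol}$.

We write $\sigma_t,s_t,h_t,\lambda_t$ for the components of $t$. Put $t\le t'$ if $\sigma_t\le\sigma_{t'}$ and $\lambda_t\subseteq\lambda_{t'}$. By coherence, this implies $C(t')\cap R_t=C(t)$.

Let $\mathrm{Adm}(t)$ be the set of bases of pre-states $t'\ge t$. Define $d(t)=d(s_t)$ and
$$W(t)=\{u\in R_t\setminus\{0\}:\exists y\in R_t\ \ \lambda(0,\langle u,y\rangle)=\mathsf{Empty}\},$$
$$\varphi^t=\bigcup_{\sigma'\in\mathrm{Adm}(t)}\Diamond_t\,\varphi[s']\qquad(\varphi\in\Phi_n).$$

Permutations act on predicates by $(\pi Z)(\pi\sigma')=\pi(Z(\sigma'))$. They act on $\lambda$ by renaming both Boolean values and labels. By invariance, a permutation fixing $I(t)$ pointwise fixes every available label, and so fixes $t$. Hence (K1) holds for pre-states.

The *default labels* at an address are $\mathsf{Full}$ for $j\le2$, $\mathsf{Sol}$ for $j=3$ in type U, and $\mathsf{Empty}$ otherwise. They obey the rules.

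**Lemma 4 (gluing).** Let $\mathcal T$ be a set of pre-states, and let $s^*\ge s_t$ for all $t\in\mathcal T$. Suppose that $\bigcup_{t\in\mathcal T}h_t$ and $\bigcup_{t\in\mathcal T}\lambda_t$ are functions and that $W(s^*)\subseteq\bigcup_{t\in\mathcal T}C(t)$. Then some pre-state $t^*$ with $s_{t^*}=s^*$ is a quiet upper bound of $\mathcal T$.

*Proof.* Extend $\bigcup\lambda_t$ by the default labels. In types U and B, extend $\bigcup h_t$ by the value $0$. ∎

Write $t\preceq t'$ if $t,t'$ have the same base $\sigma$ and $C_t(\sigma')\subseteq C_{t'}(\sigma')$ for all $\sigma'\ge\sigma$.

**Lemma 5.** Pre-states satisfy (K2) and (K3). Moreover, if $t\preceq t'$, then $\mathrm{Adm}(t)\subseteq\mathrm{Adm}(t')$ and so $\varphi^t\subseteq\varphi^{t'}$.

*Proof.* For (K3), take a quiet upper bound of $s_{t_1},s_{t_2}$. By Lemma 3(c), $R_{t_1}\cap R_{t_2}=R_t$, so Lemma 4 applies.

For (K2), let $t\le t_1$. Only the assertion about $\varphi$ needs proof. Since $\mathrm{Adm}(t_1)\subseteq\mathrm{Adm}(t)$, (2) gives $\varphi^{t_1}\cap R_t\subseteq\varphi^t$. Conversely, let $t_2\ge t$. Moving $t_2$ off $t_1$ over $t$ does not change $\Diamond_t\varphi[s_{t_2}]$. Having done so, take $t_3\ge t_1,t_2$. By Lemma 3(a),
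$$\Diamond_t\varphi[s_{t_2}]\subseteq\Diamond_{t_1}\varphi[s_{t_2}]\subseteq\Diamond_{t_1}\varphi[s_{t_3}]\subseteq\varphi^{t_1}.$$

Finally let $t\preceq t'$. In any extension of $t$, replace the labels at addresses in $R_t$ by those of $t'$. The rules concern one address at a time, so the result is a pre-state extending $t'$. ∎

The next lemma supplies separators for $\Sigma^1_n$ sets.

**Lemma 6.** Suppose the type is S or B. Let $t=(\sigma,\lambda)$ be a pre-state and $\sigma_1\ge\sigma$ a base. For $\sigma'\ge\sigma_1$, let $\tau(\sigma')$ be the restriction of $\mathrm{tr}_{\sigma_1}(\sigma')$ to $R_\sigma\times R_{\sigma'}$. There are binary predicates $M_\alpha,M_\beta$ above $\sigma_1$, with monotone complements, such that for all $\sigma'\ge\sigma_1$:

(a) If $\sigma'\in\mathrm{Adm}(t)$, then $\alpha[s']\subseteq M_\alpha(\sigma')$ and $\beta[s']\subseteq M_\beta(\sigma')$.

(b) If $\tau(\sigma')=h'{\restriction}(R_\sigma\times R_{\sigma'})$, then $M_\alpha(\sigma')_r\cap M_\beta(\sigma')_r=\emptyset$ for all $r\in R_\sigma\setminus\chi^t$.

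In type S the hypothesis of (b) always holds.

*Proof.* Say that $\sigma_2\in\mathrm{Adm}(t)$ *fits* $\sigma'$ if $s_2,s'$ have an upper bound and $h_2\cup\tau(\sigma')$ is a function. For $\varphi\in\{\alpha,\beta\}$ put
$$M_\varphi(\sigma')=\bigcup\{\Diamond_{s'}\varphi[s_2]:\sigma_2\text{ fits }\sigma'\}.$$
Invariance follows from (K1). Clause (a) holds because such a $\sigma'$ fits itself.

Suppose $\sigma',\sigma''\ge\sigma_1$, $s'\le s''$ and $\mathrm{tr}_{\sigma_1}(\sigma')\subseteq h''$. Then $\tau(\sigma')\subseteq\tau(\sigma'')$, so whatever fits $\sigma''$ fits $\sigma'$. By (2), $M_\varphi(\sigma'')\cap R_{\sigma'}\subseteq M_\varphi(\sigma')$. This proves monotonicity of the complement and half of coherence.

For the other half, let $\sigma'\le\sigma''$, and let $\sigma_2$ fit $\sigma'$, with $s_2^+\ge s_2,s'$. Let $\pi$ move $s_2^+$ off $s''$ over $s'$. Then $\pi\sigma_2$ fits $\sigma'$. It also fits $\sigma''$, by (K3), Lemma 3(c) and the equality $\tau(\sigma''){\restriction}R_{\sigma'}^2=\tau(\sigma')$. Lemma 3(a) now gives
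$$\Diamond_{s'}\varphi[s_2]=\Diamond_{s'}\varphi[\pi s_2]\subseteq M_\varphi(\sigma'').$$

For (b), let $\sigma_2,\sigma_3$ fit $\sigma'$. For $i=2,3$ take $s_i^+\ge s_i,s'$ and pre-states $(\sigma_i,\lambda_i)\ge t$. Applying a permutation, assume $I(s_2^+)\cap I(s_3^+)=I(s')$. Then $R_{s_2}\cap R_{s_3}\subseteq R_{s'}$. By the hypothesis of (b), the two functions $h_i{\restriction}(R_\sigma\times R_{s_i})$ agree with $h'$ on their common domain, so they are compatible.

By (K3) and (K4), there is a quiet upper bound $s_4$ of $s_2,s_3$. Choose a base $\sigma_4=(s_4,h_4)$ with $h_4$ extending these two functions. Then $\sigma_4\ge\sigma$. Let $\lambda_4$ agree with $\lambda$ at addresses in $R_\sigma$. Elsewhere let $\lambda_4(j,r)=\mathsf{Full}$ if $j\le2$ or if $\lambda_2$ or $\lambda_3$ gives $(j,r)$ a label other than $\mathsf{Empty}$. Let the remaining labels be $\mathsf{Empty}$. The rules hold.

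Each label $\ell$ available at $\sigma$ satisfies $\ell(\sigma_i)\subseteq\ell(\sigma_4)$ for $i=2,3$, by monotonicity. Hence
$$W(s_4)=W(s_2)\cup W(s_3)\subseteq C((\sigma_4,\lambda_4)),$$
and so $\sigma_4\in\mathrm{Adm}(t)$. Consequently $\chi[s_4]\cap R_\sigma\subseteq\chi^t$. Thus $\alpha[s_2]$ and $\beta[s_3]$ have no common pair $(r,x)$ with $r\in R_\sigma\setminus\chi^t$. By Lemma 3(b), neither do $\Diamond_{s'}\alpha[s_2]$ and $\Diamond_{s'}\beta[s_3]$. ∎

## 5. States

A pre-state $t=(\sigma,\lambda)$ is a *state*, that is, belongs to $\mathcal K_n$, if it meets the requirement for its type.

- **N.** There is no requirement.
- **S.** There is a function $J:R_t\to\omega$ over $t$ with the following property. For every $\sigma'\in\mathrm{Adm}(t)$ and $r\in R_t\setminus\chi^t$, the rows $(J(r),r)$ and $(J(r)+1,r)$ of $C_t(\sigma')$ partition $R_{\sigma'}$, and contain $\alpha[s']_r$ and $\beta[s']_r$ respectively.
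- **U.** Every $(r,x)\in\kappa^t$ is solved in $\sigma$.
- **B.** For every $r\in D(\sigma)$ there is $x\in R_t$ with $(r,x)\notin\kappa^t$.

**Inheritance.** Suppose a pre-state $t$ extends a state $t_0$. By Lemma 5, $t$ meets the requirement at addresses in $R_{t_0}$ in type S, with the same $J$. It meets it at pairs from $R_{t_0}$ in type U, and at addresses in $D(\sigma_{t_0})$ in type B.

**Lemma 7 (completion).** Let $t=(\sigma,\lambda)$ be a pre-state above a set $\mathcal T$ of states. There is a state $t^*$ above $\mathcal T$ with $s_{t^*}\ge s_t$ and $W(t^*)=W(t)$. Moreover:

(a) In types N and S, $t\preceq t^*$, and the labels with $j\le2$ are unchanged.

(b) In type B, $\lambda_{t^*}(j,r)=\lambda(j,r)$ whenever this label is available at the base of a member of $\mathcal T$.

We call $t^*$ a *completion of $t$ over $\mathcal T$*. It need not extend $t$.

*Proof.* **Type N.** Take $t^*=t$.

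**Type S.** Call $r\in R_t$ *new* if it lies in no $R_{t_0}$ with $t_0\in\mathcal T$. For new $r$, let $J(r)\ge3$ be least such that $\lambda(j,r)=\mathsf{Empty}$ for all $j\ge J(r)$.

We define pre-states $t^\xi$ with base $\sigma$ by recursion on the ordinal $\xi$. They differ from $t$ only in the rows $(J(r),r)$ and $(J(r)+1,r)$ for new $r$. Let $M^\eta_\alpha$ be given by Lemma 6 for $t^\eta$ and $\sigma_1=\sigma$.

- If $r\in\chi^{t^\eta}$ for all $\eta<\xi$, both rows get the label $\mathsf{Full}$.
- Otherwise take the least $\eta$ with $r\notin\chi^{t^\eta}$, and the $<_L$-least nice name $\dot r$ over $\sigma$ with value $r$. The first row gets the label $\sigma'\mapsto M_\alpha^\eta(\sigma')_{\dot r}$, and the second gets its complement.

Each $t^\xi$ is a pre-state above $\mathcal T$, and $t\preceq t^\xi\preceq t^\eta$ for $\eta<\xi$. By Lemma 5 the sets $\chi^{t^\xi}$ decrease. So $\chi^{t^{\xi+1}}=\chi^{t^\xi}$ for some $\xi$. Put $t^*=t^{\xi+1}$.

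If $r\notin\chi^{t^*}$ is new, its two rows come from some $\eta\le\xi$ with $r\notin\chi^{t^\eta}$. Since $\mathrm{Adm}(t^*)\subseteq\mathrm{Adm}(t^\eta)$, Lemma 6 gives the requirement at $r$. At the other addresses use inheritance, taking for $J(r)$ the least value supplied by a member of $\mathcal T$.

**Types U and B.** Put $D=\bigcup_{t_0\in\mathcal T}D(\sigma_{t_0})$. Call a label *safe* if it is absolute or available at some $\sigma_{t_0}$ with $t_0\in\mathcal T$. Let $\mathcal Q$ be the set of bases $\sigma'$ such that $s'\ge s_t$ and $\sigma'\ge\sigma_{t_0}$ for all $t_0\in\mathcal T$.

For $\sigma'\in\mathcal Q$ define $t(\sigma')=(\sigma',\lambda')$ as follows. At addresses in $R_t$, keep the safe labels of $\lambda$ and replace the others by $\mathsf{Full}$. At all other addresses use $\mathsf{Full}$, except for $\mathsf{Sol}$ in row $3$ in type U.

Call $\sigma'\in\mathcal Q$ *legal* if $W(s')\subseteq C(t(\sigma'))$. Then $t(\sigma')$ is a pre-state above $\mathcal T$, and $W(t(\sigma'))=W(t)$. The base $\sigma$ is legal. Since the labels outside $R_t$ are as large as the rules permit,
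$$\sigma'\text{ legal and }\sigma''\in\mathrm{Adm}(t(\sigma'))\ \Longrightarrow\ \sigma''\text{ legal}.\tag{4}$$

The *firm part* of $h'$ is its restriction to the pairs $(r,x)$ that are solved in $\sigma'$ or have $r\in D$. On $\mathcal Q$, write $\sigma'\sqsubseteq\sigma''$ if $s'\le s''$ and $h''$ extends the firm part of $h'$. Solved pairs then stay solved, so firm parts increase and $\sqsubseteq$ is transitive.

The firm part contains $\mathrm{tr}_{\sigma_0}(\sigma')$ whenever $\sigma_0\le\sigma_{t_0}$ for some $t_0\in\mathcal T$. Hence the values of all safe labels increase along $\sqsubseteq$, and
$$\sigma'\sqsubseteq\sigma''\ \Longrightarrow\ C(t(\sigma'))\subseteq C(t(\sigma'')).\tag{5}$$

We build a $\sqsubseteq$-increasing sequence of legal bases $\sigma^\xi$, $\xi\le\omega_1$, starting from $\sigma^0=\sigma$.

At a limit, take a quiet upper bound in $\mathcal K_{n-1}$ by (K5), with the union diagram at $\omega_1$. Equip it with a function extending all earlier firm parts and all $h_{t_0}$, $t_0\in\mathcal T$. These are compatible, since the firm parts increase and each earlier function extends every $h_{t_0}$. The resulting base is legal by quietness and (5).

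At a successor step we treat a triple $(p,\dot r,\dot x)$ consisting of a condition and two reals over $\sigma^\xi$. By CH and ccc, bookkeeping ensures that every triple over $\sigma^{\omega_1}$ is treated. Ask whether there is a legal $\sigma'\sqsupseteq\sigma^\xi$ with
$$p\wedge\|(\dot r,\dot x)\in\kappa[s']\|\ne0.\tag{6}$$
If there is none, put $\sigma^{\xi+1}=\sigma^\xi$. Otherwise obtain $\sigma^{\xi+1}$ from such a $\sigma'$ by one change. If $(r,x)\in\kappa[s']$ is unsolved and $r\notin D$, replace $h'(r,x)$ by some $y$ with $\theta^{s'}(r,x,y)$.

This alters no $h_{t_0}$ with $t_0\in\mathcal T$. Indeed, suppose $r,x\in R_{t_0}$. In type B, $r\notin D$ implies that $(r,x)$ is solved. In type U, $\sigma'\in\mathrm{Adm}(t_0)$, so $(r,x)\in\kappa[s']$ implies $(r,x)\in\kappa^{t_0}$, and again the pair is solved. Thus $\sigma^{\xi+1}\in\mathcal Q$ and $\sigma'\sqsubseteq\sigma^{\xi+1}$. By (5), $\sigma^{\xi+1}$ is legal.

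Put $t^*=t(\sigma^{\omega_1})$. We claim that every $(r,x)\in\kappa^{t^*}$ with $r\notin D$ is solved. Otherwise there are a triple $(p,\dot r,\dot x)$ over $t^*$ and $\sigma'\in\mathrm{Adm}(t^*)$ satisfying (6), where $p$ forces that $\dot r\notin D$ and that $(\dot r,\dot x)$ is unsolved in $\sigma^{\omega_1}$. By (4), $\sigma'$ is legal, and $\sigma'\sqsupseteq\sigma^\xi$ for all $\xi$. So the answer was positive when this triple was treated. The pair then became solved with a nonzero Boolean value below $p$, and it stayed solved. This is a contradiction.

In type U, $D=\emptyset$, and the claim is the requirement. In type B, the claim gives the requirement for $r\notin D$, and inheritance gives it for $r\in D$. Clause (b) holds by construction. ∎

**Proposition 8.** $\mathcal K_n$ satisfies (K1)–(K6).

*Proof.* The definition of a state is invariant under permutations. So (K1) and (K2) pass from pre-states to states. For (K3), apply Lemma 5 and complete over $\{t_1,t_2\}$.

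For (K4), take an upper bound of $\mathcal T$. Change $\lambda(0,r)$ to $\mathsf{Full}$ for all $r\notin\bigcup_{t\in\mathcal T}R_t$. The resulting pre-state is a quiet upper bound. Complete it over $\mathcal T$.

For (K5), apply (K5) in $\mathcal K_{n-1}$ and then Lemma 4. For countable length, complete over the sequence. For length $\omega_1$, every real over the union diagram is over a term of the sequence, by ccc. So the glued pre-state is already a state, by inheritance.

For (K6), apply (K6) in $\mathcal K_{n-1}$ to the real $0$, and glue. This gives a pre-state $t^+$ and a real $\rho$ over it with
$$t^+\ge t,\qquad W(s_{t^+})=W(s_t),\qquad W(t^+)=W(t),\qquad\rho\notin R_t.\tag{7}$$
Its labels outside $R_t$ are the defaults. Since $W(s_{t^+})\subseteq R_t$, **these labels may be changed in any way that obeys the rules**. Change $\lambda(0,\langle u,\rho\rangle)$ to $\mathsf{Empty}$ and complete over $\{t\}$. ∎

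This finishes the construction of all the $\mathcal K_n$.

## 6. The model

For $t\in\mathcal K_n$ and $2\le k\le n$, let $t{\restriction}k\in\mathcal K_k$ be obtained by iterating the order-preserving map $t\mapsto s_t$. We build states $t_\delta\in\mathcal K_{n_\delta}$, for $\delta<\omega_2$, such that:

**(C1)** $t_\gamma{\restriction}k\le t_\delta{\restriction}k$ whenever $\gamma<\delta$ and $k\le n_\gamma,n_\delta$.

**(C2)** $W(t_\delta)=\bigcup\{W(t_\gamma{\restriction}n_\delta):\gamma<\delta,\ n_\gamma\ge n_\delta\}$.

**Lemma 9.** For every $n\ge2$, any such sequence of length $\delta<\omega_2$ can be continued by a member of $\mathcal K_n$.

*Proof.* We use induction on $n$. For $n=2$ take the union of the diagrams.

Suppose $s\in\mathcal K_{n-1}$ continues the sequence. Then $W(s)$ is the union of the sets $W(t_\gamma{\restriction}(n-1))$ with $n_\gamma\ge n-1$. By (C2) and induction on $\gamma$, the terms with $n_\gamma=n-1$ are redundant. Each remaining term is contained in $C(t_\gamma{\restriction}n)$. So Lemma 4 applies to $s$ and the chain $\{t_\gamma{\restriction}n:n_\gamma\ge n\}$. Complete the result over this chain. ∎

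At stage $\delta$ we treat one *task*. It has a level $n\ge3$, and its conditions and names are over an earlier diagram or the empty one. Each stage gives rise to $\aleph_1$ tasks. So we can arrange that every task is treated cofinally often.

Put $n_\delta=n$, and let $t\in\mathcal K_n$ be given by Lemma 9. We choose a state $t_\delta\ge t$ with $W(t_\delta)=W(t)$, which preserves (C1) and (C2). Below, $t^+$ and $\rho$ are as in (7), and all completions are over $\{t\}$.

**Task 1** (a real $u$). Let $u'=u$ if $u\in C(t)$, and $u'=0$ otherwise. Apply (K6) to $s_t$ and $u'$, then glue and complete. This ensures that $u\in C(t)$ implies $u\in W(s_{t_\delta})$.

**Task 2** ($\varphi\in\Phi_n$, reals $\vec x$, a condition $p$). If $p\not\le\|\vec x\in\varphi^t\|$, put $t_\delta=t$. Otherwise some pre-state $t'\ge t$ has $p\wedge\|\vec x\in\varphi[s_{t'}]\|\ne0$. Change its labels $\lambda(0,r)$ to $\mathsf{Full}$ for $r\notin R_t$, and complete. Then $p\wedge\|\vec x\in\varphi[s_{t_\delta}]\|\ne0$.

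**Task 3** (types N and S; $\varphi_1,\varphi_2\in\Phi_n$, a real $a$, a condition $p$). For $i=1,2$, change $\lambda(i,\rho)$ in $t^+$ to $\mathsf{Empty}$, and let $t^i$ be a completion.

Form a pre-state with the same base that agrees with $t$ at addresses in $R_t$. At other addresses, its label is $\mathsf{Empty}$ where both $t^1$ and $t^2$ have $\mathsf{Empty}$, and $\mathsf{Full}$ otherwise. This obeys the rules; in type N it is just $t^+$. Let $t^3$ be a completion of it.

Then $t^1,t^2\preceq t^3$. By Lemma 5, $p$ is compatible with at least one of
$$\|(a,\rho)\notin\varphi_1^{t^1}\|,\qquad\|(a,\rho)\notin\varphi_2^{t^2}\|,\qquad\|(a,\rho)\in\varphi_1^{t^3}\cap\varphi_2^{t^3}\|.$$
Let $t_\delta$ be $t^1$, $t^2$ or $t^3$ accordingly.

**Task 4** (type N; the same data). For $i=1,2$, obtain $t^i$ from $t^+$ by changing $\lambda(2+i,\rho)$ to $\mathsf{Full}$. Then $t^+\preceq t^1,t^2$. So $p$ is compatible with at least one of
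$$\|(a,\rho)\in\varphi_1^{t^1}\|,\qquad\|(a,\rho)\in\varphi_2^{t^2}\|,\qquad\|(a,\rho)\notin\varphi_1^{t^+}\cup\varphi_2^{t^+}\|.$$
Let $t_\delta$ be $t^1$, $t^2$ or $t^+$ accordingly.

**Task 5** (type B; an ordinal $\gamma<\delta$ with $n_\gamma\ge n$). Take $M_\alpha,M_\beta$ from Lemma 6 for the pre-state $t_\gamma{\restriction}n$ and $\sigma_1=\sigma_t$. In $t^+$, label the rows $(3,\rho)$ and $(4,\rho)$ by their complements, coding pairs as reals. Label the row $(5,\rho)$ by
$$\sigma'\mapsto\{\langle\langle r,x\rangle,h'(r,x)\rangle:r\in R_t,\ (r,x)\text{ solved in }\sigma'\}.$$
All three are monotone predicates above $\sigma_t$. Let $t_\delta$ be a completion. By Lemma 7(b), it retains these labels.

Let $d=\bigcup_{\delta<\omega_2}d(t_\delta)$, and let $G$ be $\mathbb P_d$-generic over $L$. This forcing is ccc and has size $\aleph_2$. Every real of $L[G]$ has a name over some $t_\delta$. Task 1 adds new reals cofinally often, so $2^{\aleph_0}=\aleph_2$.

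Let $\mathcal T_n$ be the chain $\{t_\delta{\restriction}n:n_\delta\ge n\}$. From now on names are evaluated by $G$.

**Lemma 10.** The following hold in $L[G]$.

(a) For $n\ge3$ and $u\ne0$, $\mathrm{On}_n(u)$ holds iff $u\in\bigcup_{t\in\mathcal T_n}C(t)$.

(b) For $n\ge2$, $\varphi\in\Phi_n$, $t\in\mathcal T_n$ and $\vec x\in R_t$, $\varphi(\vec x)$ holds iff $\vec x\in\varphi^t$. For $n\ge3$, this is also equivalent to $\vec x\in\varphi[s_{t'}]$ for all sufficiently late $t'\in\mathcal T_n$.

*Proof.* (a) Since $W(s_t)\subseteq C(t)$, Task 1 gives
$$\bigcup_{t\in\mathcal T_n}C(t)=\bigcup_{s\in\mathcal T_{n-1}}W(s).$$
For $n=3$ apply Lemma 2. If (a) holds for $n$, then (3) and the definition of $W$ show that $\mathrm{On}_{n+1}(u)$ holds iff $u\in\bigcup_{t\in\mathcal T_n}W(t)$. This is (a) for $n+1$.

(b) For $n=2$ this is Shoenfield absoluteness. Let $n\ge3$. By the induction hypothesis, $\varphi(\vec x)$ holds iff $\vec x\in\varphi[s_{t'}]$ for some, equivalently all sufficiently late, $t'\in\mathcal T_n$. Such late states have bases in $\mathrm{Adm}(t)$, so $\varphi(\vec x)$ implies $\vec x\in\varphi^t$ by (2).

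Conversely, fix names for $\vec x$ over $t$, and let $p\le\|\vec x\in\varphi^t\|$. By (K2), this value is the same for later members of $\mathcal T_n$. So Task 2 gives $t'\in\mathcal T_n$ and an extension of $p$ forcing $\vec x\in\varphi[s_{t'}]$, and hence $\varphi(\vec x)$. By density, $\vec x\in\varphi^t$ implies $\varphi(\vec x)$. ∎

By (a) and coherence, if $t\le t'$ in $\mathcal T_n$, $r\in R_t$ and $x\in R_{t'}$, then
$$\mathrm{On}_n([j,r,x])\iff x\in\lambda_t(j,r)(\sigma_{t'}).\tag{8}$$

## 7. Proof of the theorem

Fix $n\ge3$ and work in $L[G]$.

### Failure on the $\Pi$ side in types N and S

For $i=1,2$ put $A_i=\{r:\neg\mathrm{On}_n([i,r,0])\}$. These sets are lightface $\Pi^1_n$, and they are disjoint by the rules and (8).

Suppose $p$ forces that $\varphi_1(a,\cdot)$ and $\varphi_2(a,\cdot)$ define disjoint supersets of $A_1$ and $A_2$, where $\varphi_i\in\Phi_n$. Consider Task 3 for these data. By Lemma 10, some extension of $p$ forces one of the following:

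- $\rho\in A_1$ and $\neg\varphi_1(a,\rho)$;
- $\rho\in A_2$ and $\neg\varphi_2(a,\rho)$;
- $\varphi_1(a,\rho)$ and $\varphi_2(a,\rho)$.

Each contradicts the choice of $p$.

### Failure on the $\Sigma$ side in type N

For $i=1,2$ put $B_i=\{r:\mathrm{On}_n([2+i,r,0])\}$. These are disjoint lightface $\Sigma^1_n$ sets. Suppose $p$ forces that $\neg\varphi_1(a,\cdot)$ and $\neg\varphi_2(a,\cdot)$ define disjoint supersets of them.

By Task 4 and Lemma 10, some extension of $p$ forces either $\rho\in B_i\wedge\varphi_i(a,\rho)$ for some $i$, or $\neg\varphi_1(a,\rho)\wedge\neg\varphi_2(a,\rho)$. Both are impossible.

### Separation in type S

Let $\alpha_r,\beta_r$ be disjoint, with $r$ recursive in $a$. Take $t\in\mathcal T_n$ with $r\in R_t$. By Lemma 10(b), $r\notin\chi^t$. Let $j=J(r)$, where $J$ witnesses that $t$ is a state. By (8) and Lemma 10(b), the sets
$$\{x:\mathrm{On}_n([j,r,x])\},\qquad\{x:\mathrm{On}_n([j+1,r,x])\}$$
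partition the reals and contain $\alpha_r$ and $\beta_r$ respectively. Both are $\Sigma^1_n(a)$, hence $\Delta^1_n(a)$.

### Type U

If $\exists y\,\theta(r,x,y)$, then $(r,x)\in\kappa^t$ for all late $t\in\mathcal T_n$, so the pair is solved. By (8) and Lemma 10(b), the $\Sigma^1_n$ relation
$$H(r,x,y)\iff\mathrm{On}_n([3,0,\langle\langle r,x\rangle,y\rangle])$$
therefore uniformizes $\theta$ as a function of $(r,x)$.

Any $\Sigma^1_n(a)$ relation can be written as $\exists z\,\theta(r,x,\langle y,z\rangle)$ with $r$ recursive in $a$. It is uniformized by $\exists z\,H(r,x,\langle y,z\rangle)$. This proves clause 4. As usual, reduction for $\Sigma^1_n(a)$ and $\mathrm{Sep}(\mathbf\Pi^1_n)$ follow.

For the failure on the $\Sigma$ side, reduce $\alpha,\beta$ to disjoint lightface $\Sigma^1_n$ sets $\alpha^*,\beta^*$. Suppose these are separated by disjoint $\mathbf\Pi^1_n$ sets. Then they are separated by a $\mathbf\Delta^1_n$ set $Q\supseteq\alpha^*$. Whenever $\alpha_r,\beta_r$ are complementary, $Q_r=\alpha_r$. So every $\mathbf\Delta^1_n$ set is a section of $Q$, including $\{x:(x,x)\notin Q\}$. This is absurd.

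### Type B

Suppose that the relation $\exists z\,\theta(r,x,\langle y,z\rangle)$ has a nonempty section at every $x$. By Lemma 10(b), $(r,x)\in\kappa^t$ whenever $t\in\mathcal T_n$ and $r,x\in R_t$. Since $t$ is a state, $r\notin D(\sigma_t)$, so all these pairs are solved.

Take an instance of Task 5 at a stage after $r$ appears, with address $\rho$. By (8), the given relation is uniformized by
$$\exists z\ \mathrm{On}_n([5,\rho,\langle\langle r,x\rangle,\langle y,z\rangle\rangle]).$$
This proves clause 5.

Given disjoint $\mathbf\Pi^1_n$ sets $A_0,A_1$, uniformize $\{(x,i):i<2,\ x\notin A_i\}$. The set of $x$ sent to $1$ is $\mathbf\Delta^1_n$, contains $A_0$ and misses $A_1$. So $\mathrm{Sep}(\mathbf\Pi^1_n)$ holds.

Finally let $\alpha_r,\beta_r$ be disjoint. Choose $t=t_\gamma{\restriction}n\in\mathcal T_n$ with $r\in R_t$. Then $r\notin\chi^t$. For each of the $\aleph_1$ names $\dot v$ for reals over $t$, the values $\|\dot v\in D(\sigma_{t'})\|$ increase along $\mathcal T_n$. By ccc they are eventually constant. Hence, from some stage below $\omega_2$ on, $D(\sigma_{t'})\cap R_t$ is forced to be constant.

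Consider a later instance of Task 5 for $\gamma$, with its base $\sigma_1$, predicates $M_\alpha,M_\beta$ and address $\rho$. Let $\sigma'$ range over the bases of subsequent members of $\mathcal T_n$. For each $v\in R_t$, either $v\in D(\sigma_1)$, or $v\notin D(\sigma')$ and every pair $(v,x)$ in $\sigma'$ is solved. So the hypothesis of Lemma 6(b) holds for all these $\sigma'$.

By Lemmas 6 and 10(b) and coherence, the sets
$$\bigcup_{\sigma'}M_\alpha(\sigma')_r,\qquad\bigcup_{\sigma'}M_\beta(\sigma')_r$$
are disjoint and contain $\alpha_r$ and $\beta_r$ respectively. By (8), they are defined by $\neg\mathrm{On}_n([3,\rho,\langle r,x\rangle])$ and $\neg\mathrm{On}_n([4,\rho,\langle r,x\rangle])$. So they are $\mathbf\Pi^1_n$, and $\mathrm{Sep}(\mathbf\Pi^1_n)$ separates them by a $\mathbf\Delta^1_n$ set. Thus $\mathrm{Sep}(\mathbf\Sigma^1_n)$ holds.

This proves clauses 1–5 in all four types. ∎
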